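# Exponential sums with Suzuki and Ree monodromy, and a logarithmic criterion for finite monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Katz's conjecture that an explicit family of exponential sums in characteristic 2 has geometric monodromy group Sz(q), for every q = 2^{2n+1} ≥ 8. Only q = 8 was known. We prove the analogue for all Ree groups ²G₂(q) with q ≥ 27, determine the arithmetic monodromy groups, and show that no other sums of the same shape have these groups. We also show that infinite monodromy of any geometrically irreducible sheaf of weight zero is detected at a point whose degree is logarithmic in the rank and the conductor.

## 1. Introduction

### Previous results

Consider a geometrically irreducible lisse sheaf of rank r and weight zero, with determinant of finite order. By a criterion of Katz [Ka90, 8.14], it has finite monodromy exactly when all its Frobenius eigenvalues are roots of unity. Rojas-León [RL] showed that it suffices to test points of bounded degree. His bound depends on the trace field and grows at least exponentially in r². For one sheaf of rank 4 it equals 2304402.

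Deciding finiteness for specific sheaves has therefore remained difficult. Inspired by work of Gross [Gr], Katz [Ka19] exhibited local systems on the affine line whose monodromy groups he conjectured to be the Suzuki and Ree groups. Alpöge, Katz, Navarro, O'Brien and Tiep [AKNOT] proved that in the Suzuki case the group is either Sz(q) or the full special linear group. They settled q = 8 using about 7500 hours of CPU time, and left q ≥ 32 open. I know of no earlier proof for a simple Ree group.

### The sums

Let p ∈ {2,3} and n ≥ 1. Put

$$q_0=p^n,\qquad \theta=pq_0,\qquad q=q_0\theta,\qquad t=q+1-\theta .$$

Fix ℓ ≠ p and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $\psi(a)=e^{2\pi ia/p}$. Below, k is a finite field of characteristic p, s ∈ k, and Tr is the absolute trace.

**For p = 2**, let G = Sz(q). Let $\psi_2([a,b])=i^{a^2+2b}$, a character of the Witt vectors $W_2(\mathbb F_2)$. Set

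$$Q(y)=\Big[y,\ \sum_{j=1}^n y^{1+2^j}\Big],\qquad S(k,s)=-\sum_{x\in k}\psi_2\big(\mathrm{Tr}(Q(x^t)+[0,sx])\big),$$

$$\lambda=q_0(-1+i),\qquad N=(q_0+1)t=q_0(q-1)+1 .$$

**For p = 3**, let G = ²G₂(q), and let χ be the quadratic character of $k^\times$. Set

$$f(y)=y^{q+\theta+1}-y^{\theta+2}-y^{2q_0+1}-y,\qquad S(k,s)=-\sum_{x\in k^\times}\chi(x)\,\psi\big(\mathrm{Tr}(f(x^t)+sx)\big),$$

$$\lambda=(i\sqrt3)^{2n+1},\qquad N=(q+\theta+1)t=q^2-q+1 .$$

In both cases S is the trace function of a lisse sheaf $\mathcal F$ on $\mathbb A^1_{\mathbb F_p}$, the Fourier transform of a rank one sheaf. Its rank is N−1 for p = 2 and N for p = 3.

We write $\beta^{\deg}$ for the geometrically constant rank one sheaf on which the Frobenius of the current base field acts by β.

### New results

**Theorem 1.**

(i) *The geometric monodromy group of $\mathcal F$ is G. More precisely, over $\mathbb F_q$ the sheaf $\mathcal F\otimes\lambda^{-\deg}$ is the sheaf attached to the G-cover of §3 and an irreducible representation V of G.*

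(ii) *If $\gamma^{2n+1}=\lambda$, the arithmetic monodromy group of $\mathcal F\otimes\gamma^{-\deg}$ over $\mathbb F_p$ is Aut(G). If $\gamma^{2n+1}=-\lambda$, it is Aut(G) × {±1}.*

For p = 3 one may take $\gamma=i\sqrt3$. For p = 2, the normalization $\gamma=1-(-1)^ni$ used in [AKNOT] has $\gamma^{2n+1}=\lambda$ when n ≡ 1, 2 mod 4, and $\gamma^{2n+1}=-\lambda$ otherwise.

In particular, for every m the normalized sums $S(\mathbb F_{q^m},s)/\lambda^m$ are character values of G.

**Theorem 2.** *Let $\mathcal M$ be a lisse rank one sheaf on $\mathbb A^1$ over $\overline{\mathbb F}_p$, with Swan conductor N/t at ∞. Write [t] for the map $x\mapsto x^t$. Let $\mathcal F'$ be the Fourier transform of $[t]^*\mathcal M$ if p = 2, and of $\mathcal L_\chi\otimes[t]^*\mathcal M$ if p = 3. Then $\mathcal F'$ has monodromy group G if and only if, for some c ≠ 0,*

$$\mathcal M\cong\mathcal L_{\psi_2}(\pm Q(cy))\quad(p=2),\qquad \mathcal M\cong\mathcal L_\psi(f(cy))\quad(p=3).$$

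The Suzuki sum above is Katz's, as quoted in [AKNOT]. I derived f from the Ree curve and have not compared it with the formula printed in [Ka19]. By Theorem 2, it is the only choice of this shape, up to scaling, that gives the Ree group.

The third result concerns the general problem of [RL]. In it, q is any prime power.

**Theorem 3.** *There is an absolute, effectively computable constant c with the following property. Let $X/\mathbb F_q$ be smooth and geometrically connected. Let $\mathcal H$ be a geometrically irreducible lisse sheaf on X of rank r, pure of weight zero for every complex embedding. Let b ≥ 2 satisfy*

$$\sum_i\dim H^i_c\big(\overline X,\mathcal End(\mathcal H)^{\otimes k}\big)\le b^k\quad\text{for all }k\ge1 .$$

*If $\mathcal H$ has infinite geometric monodromy, then for some*

$$m\le c\log_q b+\log_2 r$$

*there is a point of $X(\mathbb F_{q^m})$ with a Frobenius eigenvalue that is not a root of unity.*

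On a curve of genus g, with breaks at most $e_x$ at each missing geometric point x, the Euler characteristic formula allows $b=r^2(2g+2+\sum_x(1+e_x))$. For a fixed embedded X of any dimension, b is polynomial in the complexity of $\mathcal H$ [SFFK]. The bound does not involve the trace field.

The term $\log_q b$ is optimal up to the constant. To see this, remove all points of degree at most M from the base of the rank two Kloosterman sheaf. Then $b=O(q^M)$.

### Method for Theorem 1

As in [Gr] and [Ka19], the Suzuki and Ree curves give a G-cover of the line, and hence a rigid local system. The problem is to identify it with $\mathcal F$. By rigidity it suffices to compare the two at infinity.

To do this, we regard the exponential sum as a cohomology group over the local field $\mathbb F_q((1/s))$. We find a single disc in the x-line on which the phase simplifies. That disc contributes a representation visible on the Suzuki or Ree curve, and irreducibility determines the rest. No computer calculation or classification of finite simple groups is used.

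## 2. Two tools

### 2.1. Fourier transform

We use the following results of Laumon ([La, §§2.3–2.4], [Ka90, §§7.3–7.5]). Let $\mathcal A$ be an irreducible middle extension on $\mathbb A^1$ over $\overline{\mathbb F}_p$, not of the form $\mathcal L_\psi(cx)$.

* Its Fourier transform $\widehat{\mathcal A}$ is again such a sheaf, and determines $\mathcal A$.
* $\widehat{\mathcal A}$ is lisse on $\mathbb G_m$ if no ∞-slope of $\mathcal A$ equals 1. It is tame at 0 if no ∞-slope lies in (0,1). It is lisse on $\mathbb A^1$ if all ∞-slopes exceed 1.
* The inertia representation of $\widehat{\mathcal A}$ at ∞ is a sum of local Fourier transforms. There is one for each finite singularity of $\mathcal A$, and one for its part of slope > 1 at ∞. A tame singularity at 0 contributes a tame representation. A part of rank d and slope M/d > 1 contributes rank M−d and slope M/(M−d).

Consequently $\mathcal F$ and $\mathcal F'$ are geometrically irreducible. At ∞ each has a wild part of dimension N−1, with all slopes N/(N−1). For p = 3 there is also a tame line. The wild part is irreducible under inertia, since Swan conductors are integers.

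**Lemma 4.** *Let $\mathcal A_1,\mathcal A_2$ be irreducible lisse sheaves on $\mathbb A^1$ over $\overline{\mathbb F}_p$. Suppose their wild parts at ∞ are isomorphic, of dimension N−1 and slope N/(N−1). Then $\mathcal A_1\cong\mathcal A_2$.*

*Proof.* Both Fourier transforms are lisse of rank one on $\mathbb G_m$ and tame at 0, and they are isomorphic at ∞. Their ratio is lisse on $\mathbb P^1\setminus\{0\}$ and tame at 0, hence trivial. ∎

### 2.2. The contribution of a disc

Put $K=\mathbb F_q((1/s))$. For a finite extension L ⊂ $\overline K$, put $\Gamma_L=\mathrm{Aut}(\overline K/L)$.

Let $\mathcal M$ be a rank one sheaf of order dividing 12 on a dense open subset of $\mathbb A^1_L$. Write $H(\mathcal M)$ for $H^1$ of its middle extension to $\mathbb P^1_{\overline K}$.

A *disc* is a set $\Delta=\{x:|x-a|\le|r|\}$ with $a\in\overline K$ and $r\in\overline K^\times$. Put τ = (x−a)/r. The Gauss norm $|\sum c_j\tau^j|_\Delta=\max|c_j|$ is the supremum norm on Δ. It extends multiplicatively to $\overline K(x)$.

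The next lemma is a form of stationary phase. Compare [AS] for a different approach.

**Lemma 5.** *To each $\Gamma_L$-stable disc Δ one can attach a $\Gamma_L$-representation $H_\Delta(\mathcal M)$ with the following properties.*

(a) *It is a subquotient of $H(\mathcal M)$.*

(b) *Let ε ∈ L(x) with $|\varepsilon|_\Delta<1$. Then $H_\Delta(\mathcal M)$ is unchanged on tensoring $\mathcal M$ with $\mathcal L_\psi(\varepsilon)$ or, for p odd, with $\mathcal L_\chi(1+\varepsilon)$.*

(c) *If 0 ∉ Δ and Δ′ = [t](Δ), then $H_\Delta([t]^*\mathcal M)\cong H_{\Delta'}(\mathcal M)$.*

(d) *If over $\overline K$ the sheaf $\mathcal M$ is the pullback under τ of a sheaf defined over $\overline{\mathbb F}_p$, then $H_\Delta(\mathcal M)\cong H(\mathcal M)$.*

*Proof.* Let R be the $\mu_{12}(\mathbb C)$-Galois algebra over L(x) that defines $\mathcal M$. Let Y be the corresponding smooth projective curve over $\overline K$, possibly disconnected. Then $H(\mathcal M)$ is an eigenspace of $\mu_{12}(\mathbb C)$ in $H^1(Y)$.

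Let Ω be the completion of $\overline K(x)$ for $|\cdot|_\Delta$. Then $R\otimes_{L(x)}\Omega$ is a finite product of complete valued fields. Their residue fields are the function fields of smooth projective curves over $\overline{\mathbb F}_p$. Let $Y_\Delta$ be the disjoint union of these curves, and let $H_\Delta(\mathcal M)$ be the same eigenspace in $H^1(Y_\Delta)$. It depends only on the valued algebra R ⊗ Ω with its action of $\Gamma_L\times\mu_{12}(\mathbb C)$.

(a) Take the stable model of Y marked at the points above 0, 1, ∞, and let $Y_0$ be its special fibre. By uniqueness, the group action extends to this model. A residue curve of positive genus occurs as a component of every semistable model (see [BPR]). Hence there are equivariant maps

$$H^1(Y)\hookleftarrow H^1(Y_0)\twoheadrightarrow H^1(Y_\Delta),$$

given by specialization and by pullback to the normalized components. Take eigenspaces.

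(b) Each of the equations $u^p-u=\varepsilon$ and $(1+u)^2=1+\varepsilon$ has a unique solution in Ω with |u| < 1. By uniqueness it is $\Gamma_L$-invariant. So the twisting torsor is equivariantly trivial over Ω.

(c) Since p ∤ t, the map [t] is an analytic isomorphism from Δ onto the disc Δ′. It identifies the two completions equivariantly.

(d) In this case Y is the base change of $Y_\Delta$. So the dimensions agree, and (a) applies. ∎

We write O(a) for a quantity of absolute value at most |a|, and o(1) for one of absolute value less than 1. We write ∼ for congruence modulo the image of Frobenius minus the identity, for functions or for Witt vectors. Congruent arguments give isomorphic Artin–Schreier–Witt sheaves.

## 3. The G-cover

Let $C/\mathbb F_q$ be the smooth projective curve with equations

$$\eta_j^q-\eta_j=\xi^{jq_0}w\quad(1\le j\le p-1),\qquad w=\xi^q-\xi .$$

This is the Suzuki curve for p = 2 and the Ree curve for p = 3. We use the following classical facts. See [HKT, Ch. 12], [Pe] and [Gr] for the curves, and [Su] and [Wa] for the groups.

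1. G acts on C over $\mathbb F_q$. The stabilizer of the unique pole $P_\infty$ of ξ is B = U ⋊ T. Here U is a Sylow p-subgroup, and $T=\mathbb F_q^\times$ acts by $\xi\mapsto a\xi$, $\eta_j\mapsto a^{1+jq_0}\eta_j$. The map $w:C\setminus\{P_\infty\}\to\mathbb A^1$ is an étale U-cover.
2. The map C → C/G ≅ $\mathbb P^1$ has exactly one branch point besides the image of $P_\infty$. Its inertia group is cyclic of order t.
3. The group A = [U,U] consists of the translations of the $\eta_j$. The centre Z of U consists of the translations of $\eta_{p-1}$. Thus A = Z for p = 2. The nontrivial groups among U/A, A/Z and Z are irreducible $\mathbb F_p[T]$-modules of order q, and [B,B] = U.
4. G is simple. Distinct Sylow p-subgroups meet trivially, and $B=N_G(U)=N_G(B)$. The group Out(G) is cyclic of order 2n+1, represented by field automorphisms. Hence an automorphism preserving B is inner exactly when it is trivial on B/U.
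5. G has an irreducible representation V of dimension rank $\mathcal F$, unique up to duality.

The quotient C/B has coordinate $w^{q-1}$, and C/B → C/G is unramified at the image of $P_\infty$. We can therefore choose a coordinate z on C/G that vanishes at the tame branch point and satisfies $z=w^{q-1}+O(1)$ at $P_\infty$.

Pull back along $z=-s^t$. By Abhyankar's lemma we obtain an étale G-cover of the s-line $\mathbb A^1_{\mathbb F_q}$. It is geometrically connected because G is perfect. Let $\mathcal V$ be the sheaf attached to this cover and to V.

The integer t is odd and prime to |B|. So at ∞ the cover gives a totally ramified extension E/K with group B. We have $E^U=K(w)$, $E^A=K(\xi)$, and

$$-s^t=w^{q-1}\big(1+O(w^{1-q})\big).\tag{1}$$

The rank one sheaf

$$\mathcal N=\mathcal L_\psi(\xi^{(p-1)q_0}w)$$

on the ξ-line corresponds to a character ν of A that is nontrivial on Z.

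Let W be the wild part of the $\Gamma_K$-representation defined by $\mathcal F\otimes\lambda^{-\deg}$.

**Lemma 6.** *Let H be a normal subgroup of B, and put $L=E^H$. Let ρ be an irreducible representation of H with [B:H]·dim ρ = N−1. If ρ is a subquotient of $W|_{\Gamma_L}$, then $W\cong\mathrm{Ind}_H^B\rho$. If moreover ρ occurs in $V|_H$, then Theorem 1(i) holds.*

*Proof.* The restriction $W|_{\Gamma_L}$ is semisimple by Clifford's theorem. Frobenius reciprocity gives a nonzero map Ind ρ → W. It is an isomorphism, because W is irreducible of the same dimension.

If ρ occurs in V, then $V|_B$ is the sum of W and a representation of dimension at most 1. The latter is trivial on U = [B,B], hence tame. By Lemma 4, $\mathcal F$ and $\mathcal V$ are geometrically isomorphic. Therefore $\mathcal F\otimes\lambda^{-\deg}\cong\mathcal V\otimes\beta^{\deg}$ for some β.

Taking wild parts gives $W\cong W\otimes\beta^{\deg}$. Since inertia acts irreducibly on W, Schur's lemma forces β = 1. ∎

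## 4. Proof of Theorem 1(i) for the Suzuki groups

Let p = 2. Put $\Lambda(y)=\sum_{j=0}^{2n}y^{2^j}$, so that $\Lambda^2+\Lambda=y^q+y$.

Witt addition is [a,b] + [a′,b′] = [a+a′, b+b′+aa′]. Hence, whenever a has a $q_0$-th root,

$$Q(y+a)-Q(y)-Q(a)=\Big[0,\ ay+\sum_{j=1}^n(a^{2^j}y+ay^{2^j})\Big]\sim\big[0,\ \Lambda(a^{1/q_0})\,y\big].\tag{2}$$

### 4.1. Two representations of U

For $c\in\mathbb F_2$, let $\mathcal R_c$ be the Fourier transform of $\mathcal L_{\psi_2}(Q(y)+[0,cy])$, viewed on the w-line. The input has Swan conductor $q_0+1$. So $\mathcal R_0$ and $\mathcal R_1$ are lisse of rank $q_0$, pure of weight 1, geometrically irreducible, and not geometrically isomorphic. Their trace functions are complex conjugate, because −Q(y) ∼ Q(y) + [0,y].

**Lemma 7.** *Over $\mathbb F_q$, the sheaf $\mathcal R_1\otimes\lambda^{-\deg}$ is attached to the U-cover w and a representation ρ of U. The irreducible representations of U with central character ν are exactly ρ and $\rho^\vee$.*

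*Proof.* Pull back along $w=\xi^q+\xi$, and put $a=(\xi^2+\xi)^{q_0}$. Then $\Lambda(a^{1/q_0})=w$. By (2), the substitution y ↦ y+a turns Q(y) + [0,(w+1)y] into a Witt vector congruent to

$$Q(y)+[0,y]+Q(a)+[0,(w+1)a].$$

We have a ∼ 0, and

$$wa=\xi^{\theta(q_0+1)}+\xi^{q_0(\theta+1)}+\xi^{\theta+1}+\xi^{q_0+1}\sim0 .$$

Using $[\xi^2,0]-[\xi,0]=[\xi^2+\xi,\ \xi^2+\xi^3]$, we also find

$$Q(a)\sim Q(\xi^2+\xi)\sim\big[0,\ \xi^2+\xi^3+(\xi^2+\xi)(\xi^\theta+\xi^2)\big]\sim[0,\ \xi^{\theta+1}+\xi^{q_0+1}]\sim[0,\ \xi^{q_0}w].$$

So the pullback of $\mathcal R_1$ to the ξ-line is $\mathcal N\otimes M$. Here $M=H^1_c(\mathbb A^1,\mathcal L_{\psi_2}(Q(y)+[0,y]))$ is geometrically constant of rank $q_0$.

For $y\in\mathbb F_q$, the second coordinate of Tr[y,0] is

$$\sum_{0\le j<l\le 2n}y^{2^j+2^l}=\mathrm{Tr}\sum_{j=1}^n y^{1+2^j}.$$

Thus Tr Q(y) = [Tr y, 0]. The Frobenius of $\mathbb F_q$ therefore has trace $-\frac q2(1-i)=q_0\lambda$ on M. Its $q_0$ eigenvalues have absolute value $\sqrt q=|\lambda|$, so they all equal λ. It is semisimple, since M lies in $H^1$ of a curve. Hence it acts as the scalar λ.

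So $\mathcal R_1\otimes\lambda^{-\deg}$ pulls back to $\mathcal N^{\oplus q_0}$. It therefore comes from an irreducible representation ρ of U with central character ν. The dual $\rho^\vee$ corresponds geometrically to $\mathcal R_0$, so $\rho^\vee\not\cong\rho$. It has the same central character. Since $2q_0^2=[U:Z]$, there are no others. ∎

The group T permutes the nontrivial characters of Z transitively, because $(q_0+1)t\equiv1 \bmod (q-1)$. As V is faithful, $V|_Z$ contains ν. After replacing V by its dual if necessary, $V|_U$ contains ρ.

By Lemma 6, it remains to find ρ in $W|_{\Gamma_L}$ for L = K(w).

### 4.2. The disc

Let $\mathcal M=\mathcal L_{\psi_2}(Q(y)+[0,(w+1)y])$ on the y-line over L. By Lemma 7, $H(\mathcal M)=\rho\otimes\lambda^{\deg}$.

Choose $y_0\in\overline K$ with $\Lambda(y_0)=(w+1)^{q_0}$, and put $\Delta'=\{y:|y-y_0|\le1\}$. The roots of Λ lie in $\mathbb F_q$, so Δ′ is $\Gamma_L$-stable. By (2), over $\overline K$ we have $\mathcal M\cong\mathcal L_{\psi_2}(Q(y-y_0))$. Lemma 5(d) gives

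$$H_{\Delta'}(\mathcal M)\cong\rho\otimes\lambda^{\deg}.\tag{3}$$

For y ∈ Δ′ we have $|y|=|w|^{1/q_0}$ and $\Lambda(y)=w^{q_0}+O(1)$. The identity $\Lambda^2+\Lambda=y^q+y$ then gives $(y^\theta+w^2+w)^{q_0}=y+O(1)$. Therefore

$$y^\theta=w(w+1)(1+O(\delta)),\qquad \delta=w^{-2+1/q_0^2}.$$

Now $t-1=\theta(q_0-1)$, and $q-q_0$ is even. Using (1) in the last step, we get

$$(w+1)^t y^{t-1}=w^{q_0-1}(w+1)^{q-q_0}(1+O(\delta))=w^{q-1}(1+O(\delta))=s^t(1+O(\delta)).$$

In other words, on $[t]^{-1}(\Delta')$ the function $\phi(x)=sx/((w+1)x^t)$ satisfies $\phi^t=1+O(\delta)$.

This preimage consists of t discs, permuted simply transitively by $\mu_t$. The monomial φ has constant residue class on each disc, and φ(ζx) = ζφ(x) for $\zeta\in\mu_t$. So there is exactly one disc Δ on which this residue is 1. By uniqueness, Δ is $\Gamma_L$-stable.

On Δ we have φ = 1 + O(δ). Hence

$$|sx-(w+1)x^t|_\Delta\le|w|^{1+1/q_0}\,|\delta|=|w|^{-1+1/q_0+1/q_0^2}<1,$$

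because $q_0\ge2$. By Lemma 5(b), Lemma 5(c) and (3),

$$H_\Delta\big(\mathcal L_{\psi_2}(Q(x^t)+[0,sx])\big)\cong H_\Delta([t]^*\mathcal M)\cong\rho\otimes\lambda^{\deg}.$$

By Lemma 5(a), this is a $\Gamma_L$-subquotient of the stalk $\mathcal F_{\overline K}$. Lemma 6 with H = U completes the proof. ∎

## 5. Proof of Theorem 1(i) for the Ree groups

Let p = 3 and L = K(ξ). Put

$$e=q+\theta+1,\qquad a=\xi^{-1-q_0},\qquad b=\xi^{1-q},$$

so that $w=\xi^q(1-b)$.

By (1) and Hensel's lemma, there is an element $s'=-s(1+O(w^{1-q}))$ of L with $s'^{\,t}=w^{q-1}$. Since gcd(t, q−1) = 1, there is v ∈ L with $v^t=w$ and $v^{q-1}=s'$. Define

$$x_0=\xi^{1+\theta}(1+a)\,v^{2-\theta},\qquad y_0=x_0^t .$$

From θ² = 3q we get t(1+θ) + q(2−θ) = 1. Also e < q(q−1). Therefore

$$y_0=\xi\,(1+a)^t(1-b)^{2-\theta},\qquad sx_0=-\xi^e(1+a)(1-b)+o(1).$$

We have te ≡ 1 mod q, t ≡ 1 mod 3, and (2−θ)e ≡ 2 mod 3. Because n ≥ 1, the four quantities $\xi^ea^q$, $\xi^eb^2$, $\xi^{\theta+2}a^3$ and $\xi^{\theta+2}b$ are all o(1). In particular $y_0^e=\xi^e(1+a)(1+b)+o(1)$. We obtain

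$$\begin{aligned}
y_0^e+sx_0&=-\xi^{\theta+2}-\xi^{2q_0+1}+o(1),\\
y_0^{\theta+2}&=\xi^{\theta+2}-\xi^{2q_0+1}+\xi^{q_0}+o(1),\\
y_0^{2q_0+1}&=\xi^{2q_0+1}+\xi^{q_0}+o(1),\\
y_0&=\xi+o(1).
\end{aligned}$$

Write $D=\xi^{\theta+2}-\xi^{2q_0+1}+\xi^{q_0}$. In characteristic 3 these formulas give

$$y_0^e+sx_0-y_0^{2q_0+1}-y_0=-D-\xi+o(1).$$

Let Δ be the disc of points $x=x_0(1+h)$ with $|h|\le|\xi|^{-(\theta+2)/2}$. It is $\Gamma_L$-stable, since $x_0\in L$. On it, $\xi^eh^q$, $\xi^{\theta+2}h^3$ and ξh are o(1). The same congruences for the exponents give

$$\begin{aligned}
f(x^t)+sx&=(y_0^e+sx_0-y_0^{2q_0+1}-y_0)(1+h)-y_0^{\theta+2}(1+h)^2+o(1)\\
&=-D\,(2+3h+h^2)-\xi+o(1)\\
&=(D-\xi)-\xi^{\theta+2}h^2+o(1).
\end{aligned}$$

The constant term is the one defining the Ree curve:

$$D-\xi\sim\xi^{\theta+2}-\xi^{2q_0+1}\sim\xi^{2q_0}w .$$

By Lemma 5(a), (b) and (d), the stalk $\mathcal F_{\overline K}$ has the $\Gamma_L$-subquotient

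$$\mathcal N\otimes\mathcal L_\chi(x_0)\otimes H^1_c\big(\mathbb A^1_{\overline K},\mathcal L_\psi(-\xi^{\theta+2}h^2)\big)\cong\mathcal N\otimes\mathcal L_\chi(-x_0\xi^{\theta+2})\otimes(-\lambda)^{\deg}.$$

The isomorphism is the sheaf form of the Gauss sum identity $-\sum_{h\in k}\psi(\mathrm{Tr}\,ch^2)=\chi(c)(-i\sqrt3)^{[k:\mathbb F_3]}$.

Modulo squares in L, both $x_0\xi^{\theta+2}$ and $v^t\xi^{-q}=1-b$ equal ξv. Since 1−b is a square, so is $x_0\xi^{\theta+2}$. Also $\mathcal L_\chi(-1)=(-1)^{\deg}$, as q ≡ 3 mod 4.

The subquotient is therefore $\nu\otimes\lambda^{\deg}$. Since ν is wildly ramified, it occurs in $W|_{\Gamma_L}$. As [B:A] = q(q−1) = N−1, Lemma 6 gives $W\cong\mathrm{Ind}_A^B\nu$.

This representation is irreducible, so ν has q(q−1) distinct B-conjugates. These must be all the characters of A that are nontrivial on Z. The faithful representation V contains one of them, hence contains ν. Lemma 6 completes the proof. ∎

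## 6. Arithmetic monodromy and the distribution of values

**Proof of Theorem 1(ii).** Suppose $\gamma^{2n+1}=\lambda$, and let Γ be the arithmetic monodromy group over $\mathbb F_p$. By part (i), G is normal in Γ, of index dividing 2n+1.

An arithmetic Frobenius at ∞ normalizes the inertia image B. It acts on the tame quotient $B/U\cong\mathbb Z/(q-1)$ as multiplication by p, which has order 2n+1. By fact 4 of §3, the conjugation map Γ → Aut(G) is onto. Comparing orders, it is an isomorphism.

Replacing γ by −γ twists the sheaf by $(-1)^{\deg}$. The group over $\mathbb F_q$ then becomes G × {±1}, so the group over $\mathbb F_p$ becomes Γ × {±1}. ∎

The authors of [AKNOT] remark that they have no conceptual explanation for the multiplicities of the traces they computed. Theorem 1 gives a closed formula.

**Corollary 8.** *Let p = 2 and $k=\mathbb F_{q^m}$ with 4 ∤ m. Let $g_s$ be the Frobenius class at s, so that $S(k,s)=\lambda^m\,\mathrm{tr}(g_s|V)$. Let St be the Steinberg character. Then*

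$$\#\{s\in k: g_s\text{ is conjugate to }g\}=\frac{q^m-\mathrm{St}(g)-2\,\mathrm{Re}\big(\lambda^m\,\mathrm{tr}(g|V)\big)}{|C_G(g)|}.$$

*Proof.* Since t is odd and divides q²+1, it is prime to $q^m-1$. Let ω be an irreducible character of G. Then $\sum_s\omega(g_s)$ equals the sum over z ∈ k of the traces of the corresponding middle extension on the z-line. At z = 0 this holds because Frobenius fixes no nontrivial character of $\mu_t$.

This sum is computed by the compactly supported cohomology of $C\setminus G\cdot P_\infty$. The group G acts trivially on $H^2_c$. The space $H^1_c$ is an extension of $H^1(C)\cong V\oplus V^\vee$ (see [Gr]) by the Steinberg representation, and Frobenius acts trivially on the latter.

So the sum is $q^m$ for ω = 1 and −1 for ω = St. It vanishes for all other ω except the characters of V and $V^\vee$. For V, Fourier inversion gives $-q^m/\lambda^m=-\bar\lambda^m$. Now apply the orthogonality relations. ∎

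For q = 8 and m = 6 the formula gives:

| value | 14 | −2 | 2i | −2i | 1 | −1 | 0 |
|---|---|---|---|---|---|---|---|
| multiplicity | 9 | 4096 | 16512 | 16256 | 60495 | 52429 | 112347 |

After omitting s = 0, where the value is −2, these are exactly the numbers computed in [AKNOT, §1].

## 7. Proof of Theorem 2

The "if" direction follows from Theorem 1. For the converse, work over $\kappa=\overline{\mathbb F}_p$, and suppose that $\mathcal F'$ has monodromy group G.

**Step 1: the inertia image at ∞ is B.** This image J has a nontrivial normal Sylow p-subgroup. By fact 4 we may assume J ⊂ B.

The group J has an irreducible representation of dimension N−1, which is divisible by p(q−1). Hence J maps onto B/U, and J ∩ U is nonabelian. In particular J ∩ U ⊄ A. By irreducibility, J ∩ U maps onto U/A = U/[U,U]. So J = B.

**Step 2: descent.** The sheaf $\mathcal F'$ is invariant under $\mu_t$. So the fundamental group of $\mathbb G_m$, with coordinate $z=-s^t$, acts on G by conjugation.

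Its inertia group at ∞ maps onto $\mu_t$ and normalizes B. It centralizes B/U, because tame inertia is abelian. By fact 4 the whole action is inner.

Thus the G-cover descends to the punctured z-line. At ∞ it gives an extension E′ of κ((1/z)) with group B. The fixed field of U is κ((1/w)), where $w^{q-1}=z$.

**Step 3: the first layer.** Over κ((1/w)), all slopes of the wild part of V equal

$$u=\frac{(q-1)N}{t(N-1)}=1+\frac{\theta+p-2}{q}<2 .$$

Since V is faithful, every nontrivial character of U/A has Swan conductor 1. These characters therefore form one $\mu_{q-1}$-orbit of sheaves $\mathcal L_\psi(cw)$.

After rescaling w, z and s, the fixed field of A is κ((1/ξ)) with $\xi^q-\xi=w$. The group B/A acts on it as the affine group of $\mathbb F_q$. After conjugating T, we may assume that T acts by scaling ξ.

**Step 4: the remaining layers.** Write each character of A as $\mathcal L_\psi(h(\xi))$, where h is *reduced*, meaning that all its exponents are prime to p. By §§4–5, the characters nontrivial on Z all occur in the wild part of V. Herbrand's function therefore gives, for these characters,

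$$\deg h=1+q(u-1)=\theta+p-1<q-1 .$$

Decompose the character group of A under T as $X_0\oplus X_1$, where $X_0$ consists of the characters trivial on Z. Then $X_1$ is irreducible of order q. The group $X_0$ is zero for p = 2 and irreducible for p = 3.

For 0 < j < q−1, the $\mathbb F_p[T]$-module $\kappa\,\xi^j$ is isotypic. Two exponents give the same type exactly when their words of 2n+1 base-p digits differ by a rotation. Consequently every nonzero $h\in X_1$ has the form

$$h=a\,\xi^{\theta+p-1}+b\,\xi^{(p-1)q_0+1},\qquad a\ne0 .$$

For $\alpha\in\mathbb F_q^\times$, the reduced form of h(ξ+α) − h(ξ) lies in $X_0$, because U centralizes Z. For p = 2 it is therefore zero. For p = 3 it contains the term $2a\alpha\,\xi^{\theta+1}$, so by irreducibility of $X_0$ it has no linear term.

In both cases the linear coefficient must vanish. Using $\alpha^{1/\theta}=\alpha^{q_0}$ and $\alpha^{1/q_0}=\alpha^\theta$, this coefficient is

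$$-(a+b^{1/q_0})\,\alpha^{\theta+p-2}+(a^{1/\theta}+b)\,\alpha^{(p-1)q_0}.$$

Its vanishing for all α gives $b=-a^{q_0}=-a^{1/\theta}$. Hence $a\in\mathbb F_q$ and $h\sim a^{q_0}\xi^{(p-1)q_0}w$. Since $|X_1|=q$, every $a\in\mathbb F_q$ occurs.

**Step 5: conclusion.** For p = 2, the field E′ is now given by the Suzuki equation. By Lemma 7, the wild part of $\mathcal F'$ is Ind ρ or its dual. For p = 3, the sheaf $\mathcal N$ is a character of A nontrivial on Z, so the wild part of $\mathcal F'$ is Ind ν.

The local computations in §§4–5 use no relation between s and w other than (1). That relation holds here, since $-s^t=w^{q-1}$. So the wild part of $\mathcal F'$ is that of $\mathcal F$ or, for p = 2, of its dual.

By Lemma 4 the sheaves themselves are isomorphic, after the rescaling of s in Step 3. Now invert the Fourier transform, and use that $[t]^*$ is injective on rank one lisse sheaves on $\mathbb A^1$. ∎

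## 8. Proof of Theorem 3

This section is independent of the previous ones. The idea is that the trace on a simple Lie algebra has variance 1, which is too small for a family of totally real algebraic integers.

Let $\mathfrak h$ be a complex simple Lie algebra, and let Σ be a component of the automorphism group of its compact form. Let $\mu_\Sigma$ be the distribution of the trace on $\mathfrak h$ of a Haar-random element of Σ.

The k-th moment of $\mu_\Sigma$ is the trace of any element of Σ on $(\mathfrak h^{\otimes k})^{\mathfrak h}$, and is rational. The first two moments are 0 and 1. The trace is thus a nonconstant analytic function on Σ, so $\mu_\Sigma$ has no atoms.

**Lemma 9.** *There is a finite set $\mathcal P$ of real polynomials, each nonnegative on $\mathbb R$ and at least 1 at 0 and ±1, with the following property. For every $\mathfrak h$ there is $P\in\mathcal P$ with $\int P\,d\mu_\Sigma<1/6$ for all Σ.*

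*Proof.* Let μ be a finite measure without atoms such that $\int e^{\epsilon|x|}d\mu<\infty$ for some ε > 0. Polynomials are then dense in $L^2(\mu+\delta_0+\delta_1+\delta_{-1})$. Squaring a good approximation to twice the indicator function of {0,±1} gives a polynomial P of the required kind with $\int P\,d\mu<1/6$.

Taking $\mu=\sum_\Sigma\mu_\Sigma$ handles any single $\mathfrak h$. It remains to treat classical $\mathfrak h$ of large rank with one polynomial.

On the inner component in type A, the trace is $|\mathrm{tr}\,g|^2-1$ with g ∈ U(l). In the other classical types it is $((\mathrm{tr}\,g)^2\pm\mathrm{tr}\,g^2)/2$, with g in the compact symplectic group or in a component of O(l).

By Diaconis and Shahshahani [DS], each joint moment of tr g and tr g² equals that of independent Gaussians once l is large. The two components of O(l) have the same moments in degree below l, since det does not occur in those tensor powers.

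Now consider the outer component for $\mathfrak{sl}_l$, with l ≥ k. The invariant k-linear forms have a basis of products of traces, indexed by the derangements π of k letters. The automorphism $Y\mapsto-Y^{\mathsf T}$ sends the form for π to $(-1)^k$ times the form for $\pi^{-1}$. So the k-th moment counts involutions without fixed points. This is the Gaussian moment.

Hence in large rank the moments are those of one of finitely many laws. Each is the law of a nonconstant polynomial of degree at most 2 in Gaussian variables, so it has no atoms and has an exponential moment. Apply the first paragraph to the sum of these laws. ∎

The set $\mathcal P$ can be found by a finite search, since all the moments are computable.

For $P\in\mathcal P$ put $\Phi(x)=x^2+\frac32P(x)-\frac32$. Siegel [Si] proved that a totally positive algebraic integer other than 1 has mean conjugate at least 3/2. Apply this to α² when α ∉ {0,±1}. For α ∈ {0,±1} use P(α) ≥ 1. We obtain:

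$$\text{the mean of }\Phi\text{ over the conjugates of a totally real algebraic integer }\alpha\text{ is}\ \ge0.\tag{4}$$

On the other hand, if P is chosen for $\mathfrak h$ as in Lemma 9, then

$$\int\Phi\,d\mu_\Sigma<-\tfrac14.\tag{5}$$

Suppose that $\mathcal H$ has infinite geometric monodromy, and put $\mathcal E=\mathcal End(\mathcal H)$. The Lie algebra $\mathfrak g$ of the geometric monodromy group is nonzero and semisimple [De, 1.3.9]. It is a $\pi_1(X)$-subrepresentation of $\mathcal E$.

Choose a simple ideal $\mathfrak h$ of $\mathfrak g$. Let O be its orbit under the geometric fundamental group, and let j be the number of translates of O under $\pi_1(X)$.

By Clifford's theorem, the irreducible $\mathfrak g$-constituents of $\mathcal H$ are conjugate under geometric monodromy. So each translate of O contains an ideal acting nontrivially on a given constituent. That constituent is a tensor product with at least j nontrivial factors. Hence $2^j\le r$.

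Let m be a positive multiple of j. Then O defines a geometrically connected finite étale cover X′ of $X_{\mathbb F_{q^m}}$. On X′ the pullback of $\mathcal E$ has a subsheaf $\mathcal A$ with fibre $\mathfrak h$.

For k ≥ 1, the pushforward of $\mathcal A^{\otimes k}$ has fibre $\bigoplus_{\mathfrak h'\in O}\mathfrak h'^{\otimes k}$. It is therefore geometrically a summand of $\mathcal E^{\otimes k}$. The constant sheaf is a summand of $\mathcal A^{\otimes2}$, via the Killing form. So for every k ≥ 0 the Betti numbers of $\mathcal A^{\otimes k}$ sum to at most $b^{k+2}$.

Let a(x) be the Frobenius trace of $\mathcal A$ at $x\in X'(\mathbb F_{q^m})$, and let d = dim X. The geometric monodromy group of $\mathcal A$ has identity component Inn($\mathfrak h$). Hence the Frobenius trace on $H^{2d}_c(\overline{X'},\mathcal A^{\otimes k})$ is $q^{md}\int y^k\,d\mu$, where μ is an average of measures $\mu_\Sigma$ that does not depend on k.

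The trace formula and Deligne's bound [De, 3.3.1] give, for every complex embedding ι,

$$\Big|\,q^{-md}\sum_x\iota(a(x))^k-\int y^k\,d\mu\,\Big|\le b^{k+2}q^{-m/2}.\tag{6}$$

Suppose that all Frobenius eigenvalues of $\mathcal H$ on $X(\mathbb F_{q^m})$ are roots of unity. Then each a(x) is an algebraic integer. It is totally real, because $\mathcal A$ is self-dual.

Apply (6) to the monomials of Φ, and average over the embeddings of the number field generated by the a(x). By (4) and (5),

$$0\le-\tfrac14+c_1b^{c_2}q^{-m/2},$$

where $c_1$ and $c_2$ depend only on $\mathcal P$. Since b ≥ 2, this implies $m\le c\log_q b$ for an absolute constant c.

The least multiple of j exceeding $c\log_q b$ is at most $c\log_q b+\log_2 r$. For that value of m, some Frobenius eigenvalue is not a root of unity. ∎
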